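\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\title{Valuations on Alexandrov spaces. Intrinsic volumes.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\def\eps{\varepsilon}\def\RR{\mathbb R}\def\EE{\mathbb E}\def\cc{{\cal C}}
\def\ls{\lesssim}\def\la{\lessapprox}\def\qed{ Q.E.D. }
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\swapnumbers
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\begin{document}
\maketitle
\begin{abstract}
We construct intrinsic volumes of all orders on every compact Alexandrov space with curvature bounded below, and on each of its extremal subsets. No smoothability is assumed. They are additive, agree with Weyl's invariants in the smooth case, and are continuous under non-collapsing Gromov--Hausdorff convergence. The proof rests on a second order structure theorem for Alexandrov spaces.
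\end{abstract}
\setcounter{section}{-1}
\section{Introduction.}\setcounter{subsection}{1}
The theory of valuations on manifolds, which starts with \cite{al1}, carries the additive functionals of convex geometry over to curved spaces. Its basic examples are the intrinsic volumes $V_k$. On convex bodies they exist without any smoothness assumption and are continuous in the Hausdorff metric. On a closed Riemannian $n$-manifold, $V_{n-2j}$ is the integral of a polynomial of degree $j$ in the curvature tensor \cite{weyl}. The goal of this article is to construct them on Alexandrov spaces, which include both classes.

First we fix the terminology. An {\itshape Alexandrov space} is a finite dimensional length space with curvature bounded below in the sense of triangle comparison. All our spaces are compact. Convergence $X_i\to X$ is {\itshape non-collapsing} if it holds in the Gromov--Hausdorff sense, with a common lower curvature bound and $\dim X_i=\dim X$.

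\begin{definition}[\cite{pp}]
A closed set $E\subset X$ is {\itshape extremal} if, for each $q\notin E$, every local minimum point of $d(q,\cdot)|_E$ is a critical point of $d(q,\cdot)$ on $X$.
\end{definition}
Examples are $X$ itself and its boundary. Here is the main result.

\begin{theorem}\label{main}
To every extremal subset $E$ of every compact Alexandrov space $X$ one can assign real numbers $V_k(E)$, $k\ge0$, which depend only on the isometry class of $(X,E)$ and have the following properties.

(1) $V_0(E)=\chi(E)$, $V_k(E)=0$ for $k>\dim E$, and $V_{\dim X}(X)=\vol X$. Multiplying the metric by $\lambda$ multiplies $V_k$ by $\lambda^k$.

(2) $V_k(E\cup E')+V_k(E\cap E')=V_k(E)+V_k(E')$.

(3) If $X$ is a smooth Riemannian manifold, closed or with convex boundary, then $V_k(X)$ is its classical intrinsic volume.

(4) If $X_i\to X$ without collapse and extremal subsets $E_i\subset X_i$ converge to $E$, then $V_k(E_i)\to V_k(E)$.
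\end{theorem}

Alesker, in a joint project with Petrunin, conjectured that the intrinsic volumes of a non-collapsing sequence of closed Riemannian manifolds converge to numbers determined by the limit space \cite[Conjecture 3.3]{al2}. This is a special case of Theorem \ref{main}. He also conjectured that the extremal strata of a possibly collapsed limit of manifolds have intrinsic volumes \cite[Conjecture 4.10]{al2}. By additivity, Theorem \ref{main} defines them in all Alexandrov spaces.

For $n$-dimensional spaces, the continuity of $V_n$ is due to Burago, Gromov and Perelman \cite{bgp}, and that of $V_0$ follows from Perelman's stability theorem \cite{kap}. For $V_{n-2}$, the total scalar curvature, Petrunin \cite{pet2} proved a bound on manifolds. Lebedeva and Petrunin \cite{lp} proved weak convergence of the curvature tensors of non-collapsing manifolds, and asked for an extension to general Alexandrov spaces; see \cite{li} for recent partial results. These theorems concern quantities linear in the curvature, and weak convergence does not control products. Other singular settings are treated in \cite{cms} (piecewise flat spaces) and \cite{ber} (definable spaces).

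The conjectures of \cite{al2} on collapsing sequences are not proved here; for $k=0$ see \cite{fu2}. We construct total curvatures and not curvature measures, and we identify $V_{\dim E}(E)$ with the volume only for $E=X$.

The construction imitates the Gaussian kinematic formula \cite[Theorem 12.4.2]{at}. Let $F$ be a smooth nondegenerate centered Gaussian field of unit variance on a compact Riemannian manifold $X$, such that the covariance of $dF$ is the metric. Then
\begin{equation}\label{gkf}
\EE\,\chi\{F>\tau\}=\sum_kV_k(X)\rho_k(\tau),\qquad
\rho_k(\tau)=(2\pi)^{-\frac{k+1}2}H_{k-1}(\tau)e^{-\tau^2/2},
\end{equation}
where $H_j$ are the monic Hermite polynomials and $\rho_0$ is the standard Gaussian tail. The natural covariance $1-d^2/2$ need not be positive definite. However $\chi$ is a valuation, so only local laws are needed. We embed an Alexandrov space into $\RR^N$ and find a convex function $\psi$ with the following property: over any region where $\psi$ is affine up to $\delta$, the squared distance is Euclidean up to $\delta^{2-\eps}$ (Theorem \ref{flat}). On such regions $1-d^2/2$ becomes a covariance after adding a small noise. The total effect of the noise is controlled by the Monge--Amp\`ere mass of $\psi$, and tends to zero with $\delta$.

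Here is the plan of the article. Section \ref{back} collects known material.

In Section \ref{charts} we construct the embeddings and introduce straight and flat bodies.

In Section \ref{flatness} we prove the structure theorem.

In Section \ref{betti} we bound the Betti numbers of random superlevel sets.

In Section \ref{iv} we define $V_k$ and prove Theorem \ref{main}.

\section{Background.}\label{back}
We write $a\ls b$ for $a\le Cb$, and $a\approx b$ if $a\ls b\ls a$. The letters $C$ and $c$ denote large and small positive constants which may change from line to line. A {\itshape body} is a set $P=t+K\subset\RR^N$, where $K=-K$ is a convex body. Its {\itshape gauge} is the norm with unit ball $K$, and $\lambda P:=t+\lambda K$.

\subsection{Some Alexandrov geometry.}
We use \cite{akp,bgp,os,pet1} freely. A {\itshape path} is a shortest path parametrized by $[0,1]$, and $\log_za\in T_z$ is the initial velocity of a path from $z$ to $a$. Put
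$$G_a=\tfrac12d(a,\cdot)^2,\qquad D_z(a,b)=|\log_za-\log_zb|^2-d(a,b)^2,$$
where the first term of $D_z$ is the squared distance in the cone $T_z$. At bounded distances, comparison gives
\begin{equation}\label{comp}
D_z(a,b)\ge-Cd(z,a)^2d(z,b)^2,\qquad (G_a\circ\gamma)''\le(1+Cd(a,\gamma)^2)|\gamma'|^2.
\end{equation}
If $T_z$ is Euclidean and $\nu$ is a probability measure, then
\begin{equation}\label{sturm}
\iint D_z\,d\nu\,d\nu+2\Big|\int\log_z d\nu\Big|^2=2\int d(z,\cdot)^2d\nu-\iint d^2\,d\nu\,d\nu .
\end{equation}
This identity underlies the Lang--Schroeder--Sturm inequality. Let $\gamma$ be a path from $a$ to $b$, and $\nu=(1-s)\delta_a+s\delta_b$. By (\ref{comp}) at $\gamma(s)$, the right side of (\ref{sturm}) is $\ls d(z,\gamma(s))^2$, for any $z$. Hence, for Euclidean $T_z$,
\begin{equation}\label{opp}
|(1-s)\log_za+s\log_zb|\ls d(z,\gamma(s))+d(z,a)d(z,b).
\end{equation}

At almost every point $T_z$ is Euclidean and a given Lipschitz function has a linear differential. The cut locus of a point is null. For almost every pair of endpoints, almost every point of the path lies in a prescribed set of full measure.

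A semiconcave function has a gradient, with $df(w)\le\langle\nabla f,w\rangle$ and equality for $w=\nabla f$. It has a continuous gradient flow, and the flows of the functions $G_a$ preserve extremal subsets. If two $\lambda$-concave functions differ by at most $\eps$, then the distance $l$ between their gradient curves satisfies $(l^2/2)'\le\lambda l^2+2\eps$.

\subsection{Some topology.}\label{top}
Homology is singular, with coefficients in $\mathbb Z/2$. An Alexandrov space without boundary has a fundamental class \cite{mit}. Extremal subsets are Euclidean neighborhood retracts, and their class is closed under unions and intersections \cite{pp}. Let $E\subset X$ be extremal and $n=\dim X$. We need five facts.

(T1) If $(X_i,E_i)\to(X,E)$ without collapse, then for large $i$ there are homeomorphisms of pairs $o(1)$-close to the given Hausdorff approximations \cite[Theorem 9.2]{kap}.

(T2) $E$ can be covered by $O(r^{-\dim E})$ balls of radius $r$ \cite[Section 6]{fu1}.

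(T3) For $r\le1$ the rank of $H_*(E\cap B(z,r))\to H_*(E\cap B(z,Cr))$ is bounded in terms of $n$ and the curvature bound. See \cite{gro}, \cite[Section 5]{yam} and \cite[Section 5]{fu1}.

(T4) Gromov's lemma \cite{gro}, \cite[Lemma 5.1]{yam}. Let $U_a^0\Subset\dots\Subset U_a^{n+1}$ be open in $E$, for finitely many $a$. The rank of $H_*(\bigcup U_a^0)\to H_*(\bigcup U_a^{n+1})$ is at most the sum of the ranks of $H_*(\bigcap_{a\in J}U_a^i)\to H_*(\bigcap_{a\in J}U_a^{i+1})$ over $i\le n$ and $1\le|J|\le n+1$.

(T5) Let $g$ be continuous on $E$, and $A_\tau=\{g>\tau\}$. The system $H_*(A_\tau)$ is a direct sum of interval modules, called {\itshape bars} \cite{sch}. By the exact sequences of pairs, the number of bars of length at least $10e$ with an endpoint in $[b,b+e]$ is at most twice the rank of
\begin{equation}\label{rel}
H_*(A_{b-e},A_{b+3e})\to H_*(A_{b-2e},A_{b+2e}).
\end{equation}

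\subsection{Some convexity.}
The next two lemmas are variants of the Macbeath region technique \cite{bl} and of the entropic barrier \cite{be}. Let $\cc$ be the set of functions $\psi$ on $\RR^N$ such that $\psi-|t|^2$ is convex and $\|\psi\|:=\sup_t\diam\partial\psi(B(t,1))<\infty$. The {\itshape cell} of height $\delta$ of a convex function is
$$M_\delta(\psi,t)=\{t+v:\ \psi(t+v)+\psi(t-v)-2\psi(t)\le\delta\}.$$
It shrinks when a convex function is added to $\psi$. For $\psi\in\cc$ and $\delta\le1$ it lies between $B(t,\delta/\|\psi\|)$ and $B(t,\sqrt\delta)$. We denote its gauge by $\|\cdot\|_t$, and put $w_\delta(t)=\delta^N/\vol M_\delta(\psi,t)$. Nets {\itshape at height} $\delta$ are taken with respect to these gauges. Let $\partial_\delta\psi(t)$ be the set of $p$ with $\psi(t+v)\ge\psi(t)+p\cdot v-\delta$ for all $v$.

\begin{lemma}\label{cell}
Let $\psi\in\cc$ and $\delta\le1$. The following holds with constants depending only on $N$.

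(i) The width of $\partial_\delta\psi(t)$ in a direction $v$ is $\approx\delta\|v\|_t$.

(ii) If $\|t'-t\|_t\le c$, then $\|\cdot\|_{t'}\approx\|\cdot\|_t$.

(iii) There is a smooth convex $\psi^\delta$ with $\|\psi^\delta\|\ls\|\psi\|$ and $D^2\psi^\delta(t)(v,v)\approx\delta\|v\|_t^2$.

(iv) Let points $t_a$ be $c$-separated at height $\eta\le\delta$. If they lie in $cM_\delta(\psi,t)$, then $\sum w_\eta(t_a)\ls w_\delta(t)$. If they lie in a unit ball, then $\sum w_\eta(t_a)\ls\|\psi\|^N$.
\end{lemma}
{\bf Proof.} Normalize so that $\psi\ge\psi(t)=0$. Then $\psi\le\delta$ on the cell, which gives (ii). The support function of $\partial_\delta\psi(t)$ is $\inf_{s>0}(\psi(t+sv)+\delta)/s$, which gives (i).

Put $\psi^\delta(t)=\delta\log\int e^{(p\cdot t-\psi^*(p))/\delta}dp$, where $\psi^*$ is the Legendre transform. The integrand is a log-concave density, and $\partial_\delta\psi(t)$ is the set where it is at least $1/e$ times its maximum. So its covariance ellipsoid is comparable to a translate of this set, and its mean lies in $\partial_{C\delta}\psi(t)$. The mean is $\nabla\psi^\delta$ and the covariance is $\delta D^2\psi^\delta$. This proves (iii).

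Finally, $w_\eta(t_a)$ is comparable to the integral of $\det D^2\psi^\eta$ over a small cell around $t_a$. The map $\nabla\psi^\eta$ is injective and sends $cM_\delta(\psi,t)$ into $\partial_{C\delta}\psi(t)$. This proves (iv). \qed

\begin{lemma}\label{glue}
Let $\psi\in\cc$ and $0<\delta,\lambda\le1$. Each of the following can be achieved by some $\psi'\in\cc$ with $\|\psi'\|\le C(N,\lambda)\|\psi\|$.

(i) $M_\delta(\psi',t)\subset\lambda M_\delta(\psi,t)$ for all $t$.

(ii) Suppose that for each $t$ in a bounded set $Z$ we are given a convex function $u_t$, which is $\delta$-Lipschitz for $\|\cdot\|_t$ on $M_\delta(\psi,t)$. Then for every $t\in Z$ there is $t'\in Z$ with $t\in\lambda M_\delta(\psi,t')$ and $M_\eta(\psi',t)\subset M_\eta(u_{t'},t)$ for all $\eta\le\delta$.
\end{lemma}
{\bf Proof.} For (i) take $\psi+C\psi^\delta$. For (ii) take a fine net $t_a$ in $Z$, and cutoffs $\phi_a$ equal to $1$ on a few times its mesh. Put
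$$\psi'=\psi+C\psi^\delta+\sum_a\phi_a\,(u_{t_a}-u_{t_a}(t_a)).$$
The summands have bounded overlap, Lipschitz constant $\ls\|\psi\|$, and Hessian at least $-O(\delta)\|\cdot\|_t^2$. Hence, for large $C$, the function $\psi'-u_{t_a}$ is convex where $\phi_a=1$, and each $M_\delta(\psi',t)$ with $t\in Z$ lies in such a region. \qed

\section{Charts.}\label{charts}
\subsection{Existence.}
\begin{definition}
Let $X$ have curvature at least $-A$. A {\itshape chart with constant} $A$ is an $A$-bi-Lipschitz embedding $y\colon X\to\RR^N$ whose components satisfy $(y_i\circ\gamma)''\le A|\gamma'|^2$ along all paths.
\end{definition}
Uniform bi-Lipschitz embeddings are known \cite{zol}, but we also need the semiconcavity.

\begin{proposition}\label{exist}
Every $X$ has a chart, with $N$ and $A$ bounded in terms of its dimension, an upper bound on its diameter, and lower bounds on its curvature and volume.
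\end{proposition}
{\bf Proof.} Passing to the double, we may assume that $X$ has no boundary. Let $Q$ be a $\rho$-net with $\rho$ small, and $y=(G_q)_{q\in Q}$. We must separate two points $x,x'$ at distance $l$. If $l\ge4\rho$, a point of $Q$ near $x$ does it. So let $l<4\rho$.

For $a\in[0,\eta]^2$ put $f_a=\min\{d(x,\cdot)-a_1l,\ d(x',\cdot)-a_2l\}_+$. Let $\Phi_a$ be the gradient flow of $f_a^2/2$ at time $\log(1/l)$, and let $W=B(x',l/2)$. A curve starting in $\overline W$ is within $O(e^tl)$ of $x$ at time $t$, where $f_a^2/2$ is $(1+O(e^{2t}l^2))$-concave. So on $\partial W$ the map $\Phi_0$ is $O(1/l)$-Lipschitz, and $d(\Phi_a,\Phi_0)\ls\sqrt\eta$.

The sphere $\partial W$ is covered by $O(\rho^{1-n})$ balls of radius $\rho l$. Thus the $3\rho$-neighborhood of $\Phi_0(\partial W)$ has volume $O(\rho)$. For small $\rho$, and then small $\eta$, we get $q\in Q$ with $6\rho\le d(x,q)\le1/5$, at distance at least $\rho$ from all the sets $\Phi_a(\partial W)$. It suffices to show that $|d(x,q)-d(x',q)|\ge\eta l$.

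Suppose not. Move $q$ slightly to a regular point outside the cut loci of $x$ and $x'$. For $a=(\eta,0)$ the minimum in $f_a(q)$ is attained at $x$ only. We claim that the only gradient curve through $q$ runs along the path from $x$. Indeed, let $p$ be a slightly further interior point of the extended path, and let $e=f_a+d(p,\cdot)-f_a(p)\ge0$. Near the path, comparison gives $|\nabla f_a|\ge1-Ce$. So $e'\ge-Ce$ along gradient curves, and the equality $e=0$ propagates backwards.

Hence $\Phi_a^{-1}(q)$ is a single point of $B(x,l/2)$. In the same way, for $a=(0,\eta)$ it is a single point of $W$. Since $\Phi_a$ has degree one, the degree of $\Phi_a|_W$ at $q$ is $0$ in the first case and $1$ in the second. This is impossible, as $q\notin\Phi_a(\partial W)$ for all $a$. \qed

\subsection{Straight and flat bodies.}
Fix a chart. From now on constants depend only on $N$ and $A$, unless stated otherwise. In particular they do not depend on $\diam X$. A point $z$ is {\itshape generic} if $T_z$ is Euclidean and $dy_z$ is linear. Then $dy_z$ has a left inverse $L_z$ of norm at most $A$. Along a path from $z$ to $a$ we have, in each component,
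\begin{equation}\label{semi}
y(a)-y(z)-Ad(z,a)^2\le\frac{y(\gamma(s))-y(z)}s\le dy_z(\log_za)+Ad(z,a)^2 .
\end{equation}

\begin{definition}
Let $\delta$ be small. A body $P$ is {\itshape $\delta$-straight} if $(\diam P)^2\le\delta$ and there is a Borel map $\sigma\colon P\to X$ with finitely many values, all generic, with two properties. First, $|y(\sigma t)-t|\le\delta$. Second, any $\sigma t,\sigma t'$ have a midpoint $m$ with $|y(m)-(t+t')/2|\le\delta$.

It is {\itshape $\delta$-flat} if in addition $D_{\sigma t}(\sigma t',\sigma t'')\le\delta^2$ for all $t,t',t''\in P$.
\end{definition}
Both properties pass to smaller bodies and to larger $\delta$. We say that $z$ is {\itshape near} a set if $y(z)$ is within $O(\delta)$ of it.

\begin{lemma}\label{str}
Let $P=t_0+K$ be $\delta$-straight, and let $\|\cdot\|$ be the gauge of $K+B(0,\delta)$. Let $z,a$ be near $cP$, and $\Delta=y(a)-y(z)$.

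(i) If $z$ is generic, then $dy_z(\log_za)=\Delta+O(\delta\|\Delta\|)$.

(ii) Some path from $z$ to $a$ satisfies $y(\gamma(s))=y(z)+s\Delta+O(s\delta\|\Delta\|)$.

(iii) If $\|v\|\le c$, there is $z'$ with $y(z')=y(z)+v+O(\delta\|v\|)$. For $\lambda\le c$ the body $t_0+\lambda(K+B(0,\delta))$ is $O(\lambda\delta)$-straight, provided $t_0\in y(X)$.
\end{lemma}
{\bf Proof.} First let $z$ be generic and $a=\sigma t$ with $t\in\frac12P$. Take $b=\sigma t'$ with $t+t'=2y(z)+O(\delta)$. A midpoint of $a,b$ is within $O(\delta)$ of $z$, so $\log_za+\log_zb=O(\delta)$ by (\ref{opp}). The lower bounds (\ref{semi}) for $a$ and $b$ now force (i) with error $O(\delta)$. By (\ref{semi}) and a limit we get (ii) for this $a$ and all $z$, with error $O(s\delta)$.

In general put $s=\min(4\|\Delta\|,1/2)$, and choose $t\in\frac12P$ within $O(\delta)$ of $y(a)-\Delta/s$. By the first case, a path from $a$ to $\sigma t$ passes within $O(s\delta)$ of $z$ at time $s$. By (\ref{opp}),
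$$(1-s)\log_za=-s\log_z\sigma t+O(s\delta).$$
Applying $dy_z$ and the first case, we get (i), and hence (ii). For (iii), follow a path from $z$ towards a point whose image is within $O(\delta)$ of $y(z)+cv/\|v\|$. The condition on midpoints follows from (ii). \qed

\begin{lemma}\label{ext}
Let $P$ be $\delta$-straight. Let $\sigma$ be any Borel map with finitely many generic values and $|y(\sigma t)-t|\ls\delta$. Suppose that the mean of $D_{\sigma t}(\sigma t',\sigma t'')$ over $P^3$ is $\ls\delta^2$. Then $|D_z(a,b)|\ls\delta^2$ for all $z,a,b$ near $cP$ with $z$ generic.
\end{lemma}
{\bf Proof.} By (\ref{comp}) all these quantities are at least $-C\delta^2$. So we may shrink $P$ until Lemma \ref{str} applies on it. Let $\mu$ be the image under $\sigma$ of the uniform measure. Choose $z_0$ so that $D=D_{z_0}$ satisfies $\iint D\,d\mu\,d\mu\ls\delta^2$.

Call a probability measure $\nu$ {\itshape balanced at} $a$ if $\int y\,d\nu=y(a)+O(\delta)$. Then $\int\log_{z_0}d\nu=\log_{z_0}a+O(\delta)$. Write (\ref{sturm}) at $a$, and express its right side through $\log_{z_0}$ and $D$. This gives
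$$\iint D_a\,d\nu\,d\nu+2\int D(a,\cdot)\,d\nu\le\iint D\,d\nu\,d\nu+C\delta^2 .$$
For non-generic $a$ the same holds without the first term, since the right side of (\ref{sturm}) is at least $-C\delta^2$ by continuity.

Any measure of mass at most $1/2$ carried near $cP$ can be completed to a measure balanced at $a$ by adding a measure between $c\mu$ and $C\mu$. We do this three times. Starting from zero, we get $\int D(a,\cdot)\,d\mu\ls\delta^2$ for all $a$. Starting from $\delta_b/2$, we get $D(a,b)\ls\delta^2$. Starting from $(\delta_b+\delta_{b'})/4$, we get $D_a(b,b')\ls\delta^2$. \qed

\section{The flatness theorem.}\label{flatness}
\subsection{Statement and reduction.}
\begin{theorem}\label{flat}
For every $\eps>0$ there is $\psi\in\cc$, with $\|\psi\|\le C(N,A,\eps)$, such that $M_\delta(\psi,y(x))$ is $\delta^{1-\eps}$-flat for all $x\in X$ and all $\delta\le\delta_0(N,A,\eps)$.
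\end{theorem}

The proof alternates between two steps. The first turns straightness into flatness.

\begin{proposition}\label{stepF}
Let $h\le1/2$, and let $P$ be $\delta$-flat and $h\delta$-straight. There is a convex function $u$, which is $O(\log\frac1h)$-Lipschitz on $P$ for the gauge of $P$, such that $cM_h(u,t)$ is $O(h\delta)$-flat for every $t\in cP$.
\end{proposition}

The second produces straightness over any range of scales in which a packing number does not grow. Such pinching arguments appear in \cite{ln,leb}. Fix a small constant $\alpha$. Choose $k_0$ so that no ball of radius $r\le1$ contains $k_0$ points with mutual distances at least $\alpha r$. Put $\alpha_k=\alpha(2-k/k_0)$. Let $\rk(x,r)$ be the largest $k\le k_0$ such that $\overline B(x,r)$ contains $k$ points with mutual distances at least $\alpha_kr$. Thus $1\le\rk<k_0$.

\begin{proposition}\label{stepS}
There are constants $\alpha,\lambda,r_0>0$ with the following property. Let $\delta\le r\le r_0$, and let $P$ be an $r$-flat body centered on $y(X)$. Then there is a convex function $u$, which is $O(r)$-Lipschitz on $P$ for the gauge of $P$, such that $M_\delta(u,y(x))$ is $O(\delta)$-straight whenever $y(x)\in\lambda P$ and
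\begin{equation}\label{pinch}
\rk(x,s)\le\rk(x,r')\quad\mbox{for some }r'\in[r/2,r]\mbox{ and all }s\in[\delta,r'].
\end{equation}
\end{proposition}

We first deduce the theorem, and prove the propositions afterwards.

{\bf Proof of Theorem \ref{flat}.} Let $Z^k_\delta$ be the set of $x$ with $\rk(x,s)\le k$ for all $s\in[\delta,r_0]$. We prove the following statement by induction on $k$.

\smallskip
$(*)_k$ For all $\eps>0$ and $\delta\le r_0$ there is $\psi\in\cc$ with $\|\psi\|\le C_\eps\delta^{-\eps}$, such that $M_\delta(\psi,y(x))$ is $\delta$-flat for $x\in Z_\delta^k$.
\smallskip

The set $Z^0_\delta$ is empty. For $\delta=r_0$ a large multiple of $|t|^2$ works for all $x$, with constant $\sigma$.

Assume $(*)_{k-1}$, and let $x\in Z_\delta^k\setminus Z_\delta^{k-1}$. Let $r$ be the least number $2^{-j}r_0$ with $x\in Z_r^{k-1}$, or $r=r_0$ if there is none. Then (\ref{pinch}) holds. For each dyadic $r\ge\delta$, apply Proposition \ref{stepS} to the $r$-flat cells, and glue by Lemma \ref{glue}(ii). Add the resulting $O(\log\frac1\delta)$ functions to the one given by $(*)_{k-1}$. Now the cells of height $\delta$ at all points of $Z^k_\delta$ are $O(\delta)$-straight. By Lemmas \ref{str}(iii) and \ref{glue}(i), for any fixed $h$ we can make them $h\delta$-straight, with a function of norm at most $C_{h,\eps}\delta^{-\eps}$.

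Suppose that $\psi_j$ satisfies the flatness assertion of $(*)_k$ at height $\delta_j$. Add to it the function just constructed for $\delta=\delta_j$. Apply Proposition \ref{stepF} to the cells, and then both parts of Lemma \ref{glue}. After multiplying by $C\log\frac1h$ we obtain $\psi_{j+1}$, whose cells of height $\delta_{j+1}=Ch\delta_j$ are $\delta_{j+1}$-flat at all points of $Z^k_{\delta_j}$, and
$$\|\psi_{j+1}\|\le C\log\tfrac1h\,\big(\|\psi_j\|+C_{h,\eps}\delta_j^{-\eps}\big).$$
Here $C$ does not depend on $h$. Choose $h$ with $2C\log\frac1h\le(Ch)^{-\eps}$. Then $(*)_k$ follows.

Since $Z^{k_0}_\delta=X$, it remains to sum the functions of $(*)_{k_0}$ over dyadic $\delta$ with weights $\delta^{2\eps}$, to add $|t|^2$, and to rename $\eps$. \qed

\subsection{Proof of Proposition \ref{stepF}.}
The main point is that $D$ is essentially nonnegative, while its Gibbs averages form a divergence.

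Choose affine coordinates in which $P\subset B(0,C)$, and a small multiple of $P$ contains a simplex $\Sigma\supset B(0,3)$. Let $\sigma$ be the map given by $h\delta$-straightness. Fix a path for each pair of its values, and write $D(t,a,b)=D_{\sigma t}(\sigma a,\sigma b)$. By (\ref{comp}) and Lemmas \ref{str} and \ref{ext}, on $\Sigma$ we have $-Ch^2\delta^2\le D\ls\delta^2$ and
$$\log_{\sigma t}\sigma a=L_t(a-t)+e(t,a),\qquad|e|\ls h\delta,$$
with $L_t$ linear. Put $\omega(t,a)=L_t^*\big(L_t(a-t)+2e(t,a)\big)$. Expanding the squares gives
$$D(t,a,b)=(\omega(t,a)-\omega(t,b))\cdot(a-b)-\omega(a,b)\cdot(b-a)+O(h^2\delta^2).$$
Let $D^0$ denote the main term. For a finite measure $\pi$ on $\Sigma$, let $\nu_p$ be the probability measure proportional to $e^{p\cdot t/h}\pi$, and let $\bar t$ be its mean. Brackets $\langle\cdot\rangle_p$ denote averages over independent samples of $\nu_p$. Then
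\begin{equation}\label{div}
\langle D^0\rangle_p=\langle\omega(t,a)\cdot(t+a-2\bar t)\rangle_p=h\,\mathrm{div}_p\langle\omega\rangle_p .
\end{equation}

Let $T\subset B(0,1)$ be finite. By the Alexandrov--Brenier theorem there is a convex $1$-Lipschitz function $u_0$, with $u_0(0)=0$, whose subdifferentials at the points of $T$ divide the unit ball into parts of equal volume. Put $u=u_0+|t|^2$. Let $\pi^0$ be the counting measure on the vertices of $\Sigma$, and let
$$\pi=\pi^0+e^{(C_1-u)/h}1_{B(0,2)}\,dt .$$
We take $C_1$ so large that for $|p|\le5$ the vertices carry at most half of $\nu_p$.

For $|p|\ge C_2$ the measures $\nu_p$ and $\nu_p^0$ associated with $\pi$ and $\pi^0$ differ by $O(e^{-|p|/2h})$ in total variation. So (\ref{div}) gives $\int(\langle D^0\rangle_p-\langle D^0\rangle_p^0)\,dp=0$, and therefore
$$\int_{|p|\le C_2}\langle D\rangle_p\,dp=\int_{|p|\le C_2}\langle D\rangle^0_p\,dp+O(h^2\delta^2).$$
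Now $D$ vanishes when two of its arguments coincide. The $\nu_p^0$-probability of three distinct vertices $t,a,b$ is at most $\exp(-(|p\cdot(a-t)|+|p\cdot(b-t)|)/2h)$, whose integral over $|p|\le C_2$ is $O(h^2)$. Hence
\begin{equation}\label{mass}
\int_{|p|\le5}\langle|D|\rangle_p\,dp\ls h^2\delta^2 .
\end{equation}

For $t\in T$ write $M_h(u,t)=t+K_t$. By Lemma \ref{cell}(i) there is a translate $S_t$ of $chK_t^\circ$ with $2S_t\subset\partial_hu(t)\subset CS_t$. For $p\in S_t$ the function $(u(t+v)-u(t)-p\cdot v)/h$ is at most $2$ on $K_t$, and at least $c\|v\|_t-1$ everywhere. Thus $\nu_p$ dominates a fixed multiple of the uniform measure on $t+K_t$. Also $K_t$ is determined by $p$ up to bounded factors.

Call $t$ {\itshape bad} if the mean of $|D|$ over $(t+K_t)^3$ exceeds $C_3h^2\delta^2$. By (\ref{mass}), a maximal disjoint family of sets $S_t$ with $t$ bad has total volume $\ls1/C_3$. Bounded dilates of its members cover $\partial u(t)$ for all bad $t$. These subdifferentials are disjoint and have volume $\approx1/|T|$. So, for large $C_3$, at most half of $T$ is bad.

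Start with a $ch$-net $T$ of $B(0,1)$, and repeat the construction with the set of bad points. After $O(\log\frac1h)$ rounds every net point has been good once. By Lemma \ref{ext}, its body $t+cK_t$ from that round is $O(h\delta)$-flat. Since $K_t\supset B(0,ch)$, Lemma \ref{cell}(ii) shows that the sum of the functions $u$ of all rounds is as required. \qed

\subsection{Proof of Proposition \ref{stepS}.}
Rescale $X$ and $y$ by $1/r$. Then $P$ is $1$-flat in the new units, with $(\diam P)^2\le1/r$. The curvature bound acquires a factor $r^2$, and the concavity constant of $y$ a factor $r$. So the errors which they cause in second derivatives along paths are $O(\|\gamma'\|^2)$, in the notation below. Constants will be chosen in the order $c_1,\alpha,\eps_1,\Lambda,\omega,W,\lambda,r_0$. Implied constants do not depend on those not yet chosen. We differentiate along paths almost all of whose points are generic, and reach arbitrary endpoints by taking limits.

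{\itshape Step 1. Coordinates.} Take a generic $z_0$ with $y(z_0)$ very close to the center $t_0$ of $P$, and put $L=L_{z_0}$. Replace $P$ by a comparable ellipsoid, so small that Lemmas \ref{str} and \ref{ext} apply to all points below. Choose its conjugate semi-axes $v_i$ so that the $Lv_i$ are orthogonal. By Lemma \ref{str}, $|v_i|\ls|Lv_i|+1$. After shrinking $P$ by a factor $W^j$ with $j\le N$, each $|Lv_i|$ is at most $1$ or at least $W$. Let $v_1,\dots,v_m$ be the axes of the second kind. The norm of Lemma \ref{str} satisfies
$$\|v\|\approx\min_{b\in\RR^m}\Big(|b|+\big|v-\sum b_iv_i\big|\Big).$$
For a tangent vector put $\|w\|=\|dy(w)\|$.

Choose $p_i^\pm$ with $y(p_i^\pm)=y(z_0)\pm v_i+O(1)$. Put $g_i=\frac12(G_{p_i^-}-G_{p_i^+})$, with gradient $e_i=\frac12(\log_zp_i^+-\log_zp_i^-)$. The two lemmas give
\begin{equation}\label{gram}
dy_z(e_i)=v_i+O(1),\qquad\langle\log_zq,e_i\rangle=g_i(q)-g_i(z)+O(1).
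\end{equation}
Hence the Gram matrix of the $e_i$ is $\Gamma+O(1)$, where $\Gamma\ge W^2/4$ is its value at $z_0$. Write $|b|_\Gamma^2=b\cdot\Gamma b$, so that $|b|_\Gamma\approx|\sum b_iv_i|$. Define
$$\xi=\Gamma^{-1}(g-g(z_0)),\qquad\eta=y-y(z_0)-\sum\xi_iv_i,\qquad Y=(\xi,\eta),$$
and $\rho(z,z')=|Y(z)-Y(z')|$.

Decompose $w=\sum b_ie_i+w^\perp$ orthogonally. Then $\|w\|\approx|b|+|w^\perp|$, $\Gamma(d\xi(w)-b)=O(|b|)$, and $d\eta(w)=dy(w^\perp)+O(|b|)$. Therefore
\begin{equation}\label{norm}
|dY(w)|\approx\|w\|,\qquad|w|^2-|d\xi(w)|_\Gamma^2=O(\|w\|^2).
\end{equation}
By Lemma \ref{str}, $\rho(z,z')\approx\|y(z)-y(z')\|$, a path from $z$ to $z'$ has $\|\gamma'\|\ls\rho(z,z')$, and $d(z,z')\approx|\xi(z)-\xi(z')|_\Gamma+\rho(z,z')$. By part (iii) of that lemma, any $z$ can be {\itshape translated} by a small $b\in\RR^m$: there is $z'$ with
$$\rho(z,z')+|\xi(z')-\xi(z)-b|_\Gamma\ls|b| .$$

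{\itshape Step 2. The transverse distance.} Put
$$F(z,q)=\tfrac12d(z,q)^2-\tfrac12|\xi(z)-\xi(q)|_\Gamma^2,\qquad H=\sum_{i,\pm}F(\cdot,p_i^\pm).$$
Along a path, $G_q''=|\gamma'|^2-\beta_q+O(\|\gamma'\|^2)$, where $\beta_q$ is a nonnegative measure and the last term does not depend on $q$. Let $\beta=\sum\beta_{p_i^\pm}$. Then $g''=O(\beta)$, and by (\ref{norm})
\begin{equation}\label{F2}
F(\gamma,q)''=-\beta_q-(\xi-\xi(q))\cdot g''+O(\|\gamma'\|^2).
\end{equation}
From now on we stay in the region $|\xi|\le c$. Since $\xi(p_i^+)+\xi(p_i^-)=O(1/W)$, there we have
\begin{equation}\label{H2}
H''\le-\beta/2+O(\|\gamma'\|^2).
\end{equation}
The gradient of $F(\cdot,q)$ at $z$ is $\sum(\xi_i(q)-\xi_i(z))e_i-\log_zq$. Its component orthogonal to the $e_i$ is $O(\rho(z,q))$. Its product with $e_i$ is $g_i(q)-g_i(z)-\langle\log_zq,e_i\rangle+O(\rho(z,q))$. So $F$ and $H$ are Lipschitz for $\rho$, by (\ref{gram}).

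Now (\ref{H2}) shows that on a path from $z$ to $q$ the mass of $\beta$ is $O(\rho(z,q))$. Thus
\begin{equation}\label{aff}
g(\gamma(t))-g(z)=t(g(q)-g(z))+O(t\rho(z,q)).
\end{equation}
This improves the second error in (\ref{gram}) to $O(\rho(z,q))$, and so
\begin{equation}\label{lip}
|F(z,q)-F(z',q)|\ls\rho(z,z')\big(\rho(z,q)+\rho(z',q)\big).
\end{equation}

{\itshape Step 3. Descent in every direction.} Let $\Omega=\{|Y|\le\omega\}$. Let $Q$ be an $\omega$-net for $\rho$ in $\{|\xi|\le\omega,\ |\eta|\le C\}$. Call $x$ {\itshape admissible} if $\rho(x,z_0)\le\lambda$ and (\ref{pinch}) holds. Let $x$ be admissible, $z\in\Omega$, and $\rho(x,z)\ge C\delta$. We claim that one of the functions $\pm\xi_i$ or $F(\cdot,q)$, $q\in Q$, drops by at least $cc_1\rho(x,z)$ from $x$ to $z$.

This is clear if $|\xi(z)-\xi(x)|\ge c_1\rho(x,z)$. Otherwise translate $z$ by $\xi(x)-\xi(z)$, which changes $F(z,q)$ by $O(c_1\rho(x,z))$. After this, $s=d(x,z)\approx\rho(x,z)$, and $\Delta=\xi(z)-\xi(x)$ satisfies $|\Delta|_\Gamma\ls c_1s$. It suffices to find $q$ with $F(z,q)\le F(x,q)-s/10$.

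Let $a_1,\dots,a_k$ realize $k=\rk(x,r')$, and put $t=s/r'$. Choose $q_j\in Q$ with $\rho(a_j,q_j)\le\omega$. Let $q_j^t$ be the point at time $t$ on a path from $x$ to $q_j$, and let $b_j$ be its translate by $t(\xi(a_j)-\xi(q_j))$. We take $W\gg1/\omega$ and $r_0\le\omega$. By comparison, $d(q_i^t,q_j^t)^2\ge t^2d(q_i,q_j)^2-C\omega t^2$. Then (\ref{aff}) and (\ref{lip}) give
$$F(b_i,b_j)\ge t^2F(a_i,a_j)-C\omega t^2,\qquad|\xi(b_j)-\xi(x)-t(\xi(a_j)-\xi(x))|_\Gamma\ls\omega t .$$
Hence $d(b_i,b_j)^2\ge t^2d(a_i,a_j)^2-C\omega t^2$. The same computation gives $d(x,b_j)^2=t^2d(x,a_j)^2+O(\omega t^2)$.

So, for small $\omega$, the points $b_j$ lie in $\overline B(x,s')$ with $s'=(1+C\omega)s$, and are $\alpha_{k+1}s'$-separated. As $\rk(x,s')\le k$, some $b_j$ is within $3\alpha s$ of $z$. Let $q=q_j$. By (\ref{lip}),
$$F(z,q^t)-F(x,q^t)+\tfrac12|\Delta|^2_\Gamma\le-\tfrac12s^2+C(c_1+\alpha+\omega)s^2\le-\tfrac14s^2 .$$
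The triangle inequality gives $G_q(z)-G_q(x)\le(G_{q^t}(z)-G_{q^t}(x))/t$. Rewrite this in terms of $F$. The terms linear in $\Delta$ cancel up to $O(|\Delta|)$, by (\ref{aff}). We obtain $F(z,q)-F(x,q)\le-s^2/4t+C|\Delta|\le-s/10$, which proves the claim.

{\itshape Step 4. Concave functions.} In the spirit of Perelman's construction of concave functions \cite[Section 7]{pet1}, put
$$S=\eps_1\Big(H+\sum_i\eta_i\Big)-\Lambda|Y|^2 .$$
Along a path, $\sum y_i''=-\mu+O(\|\gamma'\|^2)$ with $\mu\ge0$, and $|y''|\ls\mu+\|\gamma'\|^2$. Also $\eta''=y''+O(\beta/W)$ and $\xi''=O(\beta/W^2)$. By (\ref{norm}) and (\ref{H2}), on $\Omega$ we have
$$S''\le-(\eps_1/4-C\Lambda\omega)(\beta+\mu)-(c\Lambda-C)\|\gamma'\|^2 .$$
Moreover $S$ is $O(\eps_1+\Lambda\omega)$-Lipschitz for $\rho$. Take $\eps_1\ll c_1$, then $\Lambda$ large, then $\omega\ll\eps_1/\Lambda$. Let $\cal F$ consist of the functions of Step 3 with $S$ added. By (\ref{F2}), each $f\in\cal F$ satisfies $f''\le-2c_2|y''|$ for some $c_2>0$. Hence on a path in $\Omega$ from $a$ to $b$,
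\begin{equation}\label{dom}
f(\gamma(s))-(1-s)f(a)-sf(b)\ge2c_2\,|y(\gamma(s))-(1-s)y(a)-sy(b)| .
\end{equation}
By Step 3, for admissible $x$ and all $z\in\Omega$,
\begin{equation}\label{desc}
\min_{f\in\cal F}\,(f(z)-f(x))\le C\delta-c\rho(x,z).
\end{equation}

Assume for now that $\delta\le\lambda\ll\omega^4$. Fix one admissible point $x_1$; if there is none, there is nothing to prove. Let $\Omega'$ be the set of $z\in\Omega$ with $f(z)\ge f(x_1)-\omega^2$ for all $f\in\cal F$. By (\ref{desc}) it lies between $\{|Y|\le c\omega^2\}$ and $\{|Y|\le C\omega^2\}$. So our paths between its points stay in $\Omega$, and by (\ref{dom}) they stay in $\Omega'$.

By (\ref{desc}) and separation of convex sets, for each admissible $x$ some convex combination $f$ of $\cal F$ satisfies $f\le f(x)+C\delta$ on $\Omega'$. Round its coefficients to a fixed fine net in the simplex. We get a list of boundedly many functions $f$, all satisfying (\ref{dom}), such that for each admissible $x$ one of them satisfies
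\begin{equation}\label{max}
f(z)\le f(x)+C\delta+\tfrac12c_2\|y(z)-y(x)\|\qquad(z\in\Omega').
\end{equation}

{\itshape Step 5. The convex function.} For $f$ in the list put
$$u_f(t)=\min_{z\in\Omega'}\big(c_2\|y(z)-t\|-f(z)\big).$$
It is Lipschitz for $\|\cdot\|$, and convex by (\ref{dom}), since $\|v\|\le|v|$. Let $u$ be the sum of all $u_f$ and of a large quadratic form comparable to $\|t-t_0\|^2$. Let $x$ and $f$ satisfy (\ref{max}), and put $M=M_\delta(u,y(x))$. The quadratic term gives $\|v\|^2\ls\delta$ for $y(x)+v\in M$. In the original units this is the required bound on $\diam M$.

Let $y(x)\pm v\in M$, let $z_\pm$ realize $u_f(y(x)\pm v)$, and let $e$ be the mean of the two errors $\|y(z_\pm)-y(x)\mp v\|$. Applying (\ref{dom}) and (\ref{max}) at a midpoint of $z_\pm$, we get
$$\tfrac12\sum_\pm u_f(y(x)\pm v)\ge-f(x)-C\delta+\tfrac12c_2e .$$
The left side is at most $u_f(y(x))+\delta\le-f(x)+\delta$. So $e\ls\delta$. By Lemma \ref{str}(iii), for every $t\in M$ we find $\sigma t\in\Omega'$ with
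$$|y(\sigma t)-t|\ls\delta,\qquad f(\sigma t)\ge-u_f(t)-C\delta .$$
Let $z$ be a midpoint of $\sigma t,\sigma t'$, and use it as a competitor for $u_f((t+t')/2)$. By (\ref{dom}),
$$c_2\Big|y(z)-\frac{t+t'}2\Big|\le\frac{u_f(t)+u_f(t')}2-u_f\Big(\frac{t+t'}2\Big)+C\delta\ls\delta .$$
Thus $M$ is $O(\delta)$-straight.

If $\delta>\lambda$, the quadratic term alone suffices, by Lemma \ref{str}. Finally we decrease $\lambda$ to compensate for the shrinking of $P$ in Step 1. \qed

\section{Betti numbers of superlevel sets.}\label{betti}
Fix a small $\eps_0=\eps_0(N)$. Call $\psi\in\cc$ {\itshape tame} if, for some $\eps\le\eps_0$ and all small $\delta$, its cells of height $\delta$ centered on $y(X)$ are $O(s)$-flat, where $s=\delta^{1-\eps}$. Tame functions exist by Theorem \ref{flat}, and remain tame when a convex function of finite norm is added.

Fix a tame $\psi$ and an extremal set $E$. Constants may now depend on the bounds in this definition. We write $a\la b$ for $a\ls\delta^{-C\eps_0}b$. Here and below, constants in exponents depend only on $N$. Functions on $\RR^N$ are regarded as functions on $X$ by means of $y$.

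\subsection{Flows along cells.}
\begin{lemma}\label{flow}
Let $P$ be $s$-straight, and let $y(z),y(p)$ be within $O(s)$ of $cP$. Then $dy_z(\nabla G_p)=y(z)-y(p)+O(s)$.
\end{lemma}
{\bf Proof.} Take $p'$ with $y(p')=2y(z)-y(p)+O(s)$, and let $w=\log_zp'$ be given by Lemma \ref{str}(ii). Then $dy_z(w)=y(z)-y(p)+O(s)$. A midpoint of $p,p'$ is within $O(s)$ of $z$. As in the proof of (\ref{opp}), every $v=\log_zp$ satisfies $|v|^2+|w|^2+2\langle v,w\rangle\ls s^2$. We have $|\nabla G_p|\le|v|$ and $\langle\nabla G_p,w\rangle\ge dG_p(w)=-\max_v\langle v,w\rangle$. So $\nabla G_p$ is within $O(s)$ of $w$. \qed

\begin{lemma}\label{content}
Let $S\subset E$, and let $y(S)$ be covered by $k$ bodies $cM_\delta(\psi,t)$. For $\rho\le c$ let $S_\rho$ be the set of $z\in E$ with $\|y(z)-t\|_t<\rho$ for some $t\in y(S)$. Then the rank of $H_*(S)\to H_*(S_\rho)$ is $\la k\rho^{-N}$.
\end{lemma}
{\bf Proof.} Let $t+K$ be the cell at $t=y(z)$. For $r\le c\delta/s$ let $U(z,r)$ be the preimage in $E$ of the interior of $t+r(K+B(0,s))$. Let $v_i$ be conjugate semi-axes of a small ellipsoid comparable to $K$, and take $p$ with $y(p)=t\pm v_i+O(s)$. By Lemma \ref{flow}, the flow of $G_p$ for a time $O(r)$ acts on $y$ as a dilation about $t\pm v_i$, up to $O(rs)$.

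Such dilations annihilate the coordinates of $y-t$ one after another, except along axes of length $O(s)$, where nothing needs to be done. The times are continuous in the initial point. So $U(z,r)$ deforms inside $U(z,Cr)$ into $B(z,Crs)$. By (T3), the rank of $H_*(U(z,r))\to H_*(U(z,C'r))$ is bounded.

Cover $S$ by $\la k\rho^{-N}$ sets $U(z,r)$ with $r\approx\rho\delta/s$ and bounded overlap. Apply (T4) to their dilates by powers of a large constant. Each inclusion of intersections factors through an inclusion of the kind just treated. \qed

Suppose that $|\nabla g|\le R$ and $|D^2g(v,v)|\le R\delta\|v\|^2_t$ on $cM_\delta(\psi,t)$, where $R\ge1$ and $t\in y(X)$. Put $h=CRs$. We call $t$ {\itshape steep} if the dual norm $\|\nabla g(t)\|_t^*$ exceeds $h$. We call it {\itshape critical} if it is not steep and $|g(t)|\le2h$. If it is neither, then $|g|>10R\delta$ on $cM_\delta(\psi,t)$.

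\begin{lemma}\label{push}
If $t$ is steep, there is a deformation of $E$, supported over $cM_\delta(\psi,t)$, along which $g$ does not decrease. Over half of this body $g$ increases by at least $10R\delta$. The displacement in $\|\cdot\|_t$ may be made smaller than any constant by increasing $C$. The same deformation serves for every $g'$ with $\|\nabla g'-\nabla g\|_t^*\ls R\delta$.
\end{lemma}
{\bf Proof.} Choose $v$ of small fixed norm $\|v\|_t$ maximizing $\nabla g(t)\cdot v$, and $p$ with $y(p)=t-v+O(s)$. Over a still smaller multiple of the cell, Lemma \ref{flow} shows that $g$ and $g'$ grow at rate at least $ch$ along the flow of $G_p$. Run this flow for a short time multiplied by a cutoff. \qed

\subsection{The main estimate.}
\begin{proposition}\label{bars}
Let $P=cM_\delta(\psi,t_0)$, and let $f$ have $C^2$-norm at most $R\delta$ for the gauge of $P$, with $f=-2\delta$ near $\partial P$. Let $\ell$ be uniformly distributed among the affine functions with $|\ell|\le\delta$ on $P$. Put $A_\tau=E\cap y^{-1}(P)\cap\{f+\ell>\tau\}$. Then the expected total Betti number of $A_0$ is $\la R^C$. For small $\eta/\delta$, the expected number of bars which contain $0$ and have an endpoint in $[-\eta,\eta]$ is $\la R^C(\eta/\delta)^{1/2}$.

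The same holds with $\delta=1$ and no boundary condition if $P$ is a large ball containing $y(X)$. The constants then depend on its radius.
\end{proposition}
{\bf Proof.} In the first case replace $\psi$ by $\psi+\psi^\delta$. This changes the cells of height $\delta$ by bounded factors. In both cases $g=f+\ell$ now satisfies the bounds preceding Lemma \ref{push}, with $O(R)$ in place of $R$, at every small height $\eta\le c\delta$.

Take a fine net in $y(X)\cap P$ at height $\eta$, and let $k_\eta$ be the number of its critical points. The $1$-jet of $\ell$ at a net point $t$ is uniform in a set of volume $\approx\delta w$, where $w=\delta^N/\vol P$. The jets making $t$ critical fill a volume $\ls(R\eta^{-\eps})^{N+1}\eta\,w_\eta(t)$. By Lemma \ref{cell}(iv),
\begin{equation}\label{count}
\EE k_\eta\ls(R\eta^{-\eps})^{N+1}\eta/\delta .
\end{equation}

Let $e=\eta/10$ and $|b|\le\eta$. Compose the deformations of Lemma \ref{push} at the steep net points whose small cells meet $\{|g|\le2\eta\}$. The result maps $A_{b-e}$ into $A_{b+3e}\cup W$, where $W$ is the open set lying over the small cells at the critical points. By excision, the rank of (\ref{rel}) is at most that of
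$$H_*(A_{b-e}\cap W,\ A_{b+3e}\cap W)\to H_*(A_{b-2e},A_{b+2e}).$$
On $W$ the function $g$ is $O(R\eta^{1-\eps})$-Lipschitz for the cell gauges. So the first pair can be thickened twice by $\rho\approx\eta^\eps/R$ inside the second. By the exact sequences of these pairs and Lemma \ref{content}, the rank is $\ls R^C\eta^{-C\eps_0}k_\eta$.

By (T5) this also bounds the number of bars containing $0$ whose nearest endpoint is at distance between $\eta/2$ and $\eta$. Sum over dyadic $\eta$ using (\ref{count}). Almost surely $0$ is not an endpoint, because $\ell$ has a random constant term. The remaining bars contain $[-c\delta,c\delta]$, and their number is $\la R^C$ by Lemma \ref{content}. \qed

\section{Intrinsic volumes.}\label{iv}
\subsection{The construction.}
Let $C=(C_{ij})$ be a symmetric matrix indexed by a finite set $I$, not necessarily positive. Call a function $\Xi$ on $\RR^I$ {\itshape local} if almost everywhere $\Xi(\zeta)=\sum_J\Xi_J(\zeta_J)$, where each block $C_J$ is positive definite and each $\Xi_J$ is integrable for all nondegenerate Gaussian laws. Put
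$$\EE_C\,\Xi=\sum_J\int\Xi_J\,d{\cal N}(0,C_J).$$
This does not depend on the decomposition. Indeed, let $\Pi_J$ integrate the variables outside $J$ against the standard Gaussian law. A function of $\zeta_J$ is the sum of its Hoeffding components $\sum_{J''\subset J'}(-1)^{|J'\setminus J''|}\Pi_{J''}$ over $J'\subset J$, and its other components vanish. It follows that
\begin{equation}\label{hoef}
\EE_C\,\Xi=\sum_Jn_J\int\Xi\,d{\cal N}(0,C_J\oplus\mathrm{Id}),
\end{equation}
with integers $n_J$ depending only on the family of sets allowed in the decomposition.

\begin{definition}
A {\itshape $\delta$-field} consists of the following data.

(a) A fine net $t_a$ in $y(X)$ at height $\delta$, and a partition of unity $\phi_a$ near $y(X)$. The function $\phi_a$ is supported in a small multiple of the cell at $t_a$, and has bounded $C^2$-norm for its gauge.

(b) For each $a$, a simplex in that multiple of the cell, comparable to the cell. Let $t_i$, $i\in I$, be the vertices of all these simplices.

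(c) Points $x_i\in X$ with $|y(x_i)-t_i|\ls s$, and the matrix
$$C_{ij}=1-\tfrac12d(x_i,x_j)^2+\theta^2\,1_{i=j},\qquad\theta=\delta^{1-2\eps}.$$
Errors $O(s^2)$ in $C_{ij}$ are allowed, and only entries with nearby $t_i,t_j$ matter.

For $\zeta\in\RR^I$ put $F=\sum\phi_a\ell_a$, where $\ell_a$ is affine and equals $\zeta_i$ at each vertex $t_i$ of the $a$-th simplex.
\end{definition}

Consider the boundedly many indices near a given $a$, and a generic $z$ with $y(z)$ very close to $t_a$. Put $w_i=\log_zx_i$. By Lemmas \ref{str} and \ref{ext},
$$d(x_i,x_j)^2=|w_i-w_j|^2+O(s^2),\qquad w_i=L_z(t_i-t_a)+O(s),\qquad|w_i|^2\ls s .$$
So this block of $C$ is the covariance of
$$Z_0(1-\tfrac12|w_i|^2)+\langle Z,w_i\rangle+\mbox{noise},$$
where $Z_0,Z$ are standard Gaussian and the independent noise has covariance $\theta^2\,\mathrm{Id}+O(s^2)\approx\theta^2\,\mathrm{Id}$. In particular the block is positive definite. Under this law,
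\begin{equation}\label{model}
F(t)=Z_0+\langle Z,L_z(t-t_a)\rangle+\mbox{(error of $C^2$-norm}\la R\delta)
\end{equation}
near $t_a$. Here the norm refers to the gauge of the cell, and $R-1$ is the length of the underlying standard Gaussian vector, which has bounded dimension.

Put $\Xi_\tau(\zeta)=\chi(E\cap\{F>\tau\})$. Adding an affine function to $F$ amounts to a shift of $\zeta$. So the second part of Proposition \ref{bars} shows that $\Xi_\tau$ is defined almost everywhere, and is integrable for all nondegenerate Gaussian laws.

Next we check locality. Suppose that $f,f'$ agree outside a small cell. Let $\phi$ be a cutoff equal to $1$ near this cell and supported inside a larger multiple $P$ of it. On $P$ put $\tilde f=\phi f+(1-\phi)(\ell-2\delta)$, where $\ell$ is affine and $|\ell|\le\delta$, and define $\tilde f'$ likewise. By excision, for subsets of $E$,
\begin{equation}\label{exc}
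\chi\{f>0\}-\chi\{f'>0\}=\chi\{\tilde f>0\}-\chi\{\tilde f'>0\}
\end{equation}
whenever the four sets have finite Betti numbers. Hence the effect on $\Xi_\tau$ of changing one variable depends only on nearby variables. Replace the variables one at a time by independent standard Gaussians, and average. This shows that $\Xi_\tau$ is local. We put
$$e_F(\tau)=\EE_C\,\Xi_\tau .$$
Let $n(E)$ be the least number of unit balls covering $E$.

\begin{proposition}\label{cauchy}
If $F,F'$ are $\delta$-fields and $|\tau-\tau'|\le\delta$, then
$$|e_F(\tau)-e_{F'}(\tau')|\la\delta\,e^{-c\tau^2}n(E).$$
The fields may be built from comparable cells, and with different exponents $\eps$ for which $\psi$ is tame.
\end{proposition}
{\bf Proof.} Join the two matrices, with entries $1-\frac12d^2$ between the two index sets. As above, its local blocks are positive definite, and (\ref{model}) holds for both fields with the same $Z_0,Z$. Pass from $F-\tau$ to $F'-\tau'$ by adding the terms $\phi_a(F'-\tau'-F+\tau)$ one at a time. Let $f,f'$ be the functions before and after step $a$, and let $\Delta_a$ be the change in the Euler characteristic. By (\ref{exc}) it depends only on nearby variables, so its expectation is a genuine one.

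Use (\ref{model}) to define criticality for $f$, with threshold $h\la R\delta$. If $t_a$ is not critical, then $\Delta_a=0$. Indeed, either $\{f>0\}=\{f'>0\}$, or the deformation of Lemma \ref{push} gives mutually inverse homotopy equivalences between these sets.

If $t_a$ is critical, then $R\gtrsim|\tau|$ and
\begin{equation}\label{event}
|Z_0-\tau|\la R\delta,\qquad|\langle Z,L_zv_j\rangle|\la R\delta\quad(j=1,\dots,N).
\end{equation}
Here $v_j$ are conjugate semi-axes of an ellipsoid comparable to the cell, chosen so that the $L_zv_j$ are orthogonal. We have $|v_j|\ls|L_zv_j|+s$. Also $R\le\delta^{-\eps}$ outside an event of probability smaller than any power of $\delta$. So (\ref{event}) has probability
$$\la\delta\prod_j(\delta/|v_j|)\ls\delta\,w_\delta(t_a).$$

Now add to both fields an affine function $\ell$ with $|\ell|\le\delta$ on $P$. This shifts the nearby variables by $O(\delta)$, which is less than $\theta$. So it changes their density by a factor at most $e^{CR}$, and preserves the form of (\ref{event}). Average over $\ell$, using the same $\ell$ in (\ref{exc}). The function $\tilde f$ becomes $\phi f-2\delta(1-\phi)+\ell$. On the event (\ref{event}), Proposition \ref{bars} applies to it and to $\tilde f'$. Thus $\EE|\Delta_a|$ is $\la$ the integral of $e^{CR}$ over this event. By H\"older's inequality and the bound $w_\delta\gtrsim\delta^N$,
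$$\EE|\Delta_a|\la e^{-c\tau^2}\delta\,w_\delta(t_a).$$
Sum over the cells meeting $y(E)$, using Lemma \ref{cell}(iv). \qed

Choose $\eps_0$ so that the loss hidden in $\la$ is at most $\delta^{-1/2}$. Comparing the heights $\delta$ and $\delta/2$, we see that the limit $e(\tau)=\lim_{\delta\to0}e_F(\tau)$ exists and does not depend on the fields. Moreover
\begin{equation}\label{rate}
|e(\tau)-e_F(\tau)|\ls\delta^{1/2}e^{-c\tau^2}n(E).
\end{equation}
For a fixed field, $\Xi_\tau=\chi(E)1_{\tau<0}$ unless $|\zeta|\gtrsim|\tau|$. By (\ref{hoef}) and Proposition \ref{bars}, $e_F(\tau)$ tends to $0$ as $\tau\to+\infty$, and to $\chi(E)$ as $\tau\to-\infty$. Moving $\tau$ in steps of a fixed size $\delta$ and using Proposition \ref{cauchy}, we get
\begin{equation}\label{tail}
|e(\tau)-\chi(E)\rho_0(\tau)|\ls e^{-c\tau^2}n(E).
\end{equation}

\begin{definition}
Put $V_0(E)=\chi(E)$, and for $k\ge1$
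$$V_k(E)=\frac{(2\pi)^{k/2}}{(k-1)!}\int_\RR\big(e(\tau)-\chi(E)\rho_0(\tau)\big)H_{k-1}(\tau)\,d\tau .$$
\end{definition}
This is the usual inversion of (\ref{gkf}) by orthogonality of the Hermite polynomials.

\subsection{Independence of the choices.}
\begin{lemma}\label{cont}
Let $(X_i,E_i)\to(X,E)$ without collapse. Let charts $y_i\to y$ and tame functions $\psi_i\to\psi$ converge locally uniformly, with uniform constants. Then $e_i\to e$ pointwise, and $V_k(E_i)\to V_k(E)$.
\end{lemma}
{\bf Proof.} Fix a $\delta$-field for $X$. Moving its points to $X_i$ gives $\delta$-fields for $X_i$, for large $i$, with the same function $F$ and converging matrices. By (\ref{hoef}), (\ref{rate}) and (\ref{tail}), it suffices to prove that the expectations of $\Xi_\tau$ converge for converging nondegenerate Gaussian laws.

Replace $\Xi_\tau$ by the Euler characteristic of the image of $H_*\{F>\tau+\eta\}$ in $H_*\{F>\tau-\eta\}$. By Proposition \ref{bars} this changes the expectations by $O(\eta^{1/2})$, uniformly in $i$. The new quantity is bounded by a polynomial in $|\zeta|$, by Lemma \ref{content}. By (T1) it converges unless $\tau\pm\eta$ is an endpoint of a bar of $F|_E$, which has probability zero. \qed

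\begin{proposition}\label{indep}
The function $e$ depends only on $(X,E)$.
\end{proposition}
{\bf Proof.} Let $\psi,\psi'$ be tame for the same chart. For $a>0$ the cells of $\psi+a\psi'$ are comparable to those of $\psi+\psi'$, so they give the same $e$. Let $a\to0$ and use Lemma \ref{cont}. By symmetry, $e$ does not depend on $\psi$.

Consequently, in Lemma \ref{cont} it is enough that the charts converge with uniform constants. Indeed, take $\psi_i$ from Theorem \ref{flat}, normalize them by affine functions, pass to a convergent subsequence, and add to all of them a function tame for the limit.

Now let $y,y'$ be two charts. The charts $(y,ay')$, $0\le a\le1$, have uniform constants. For $a>0$ they differ by invertible linear maps, which carry $\delta$-fields to $\delta$-fields. Letting $a\to0$, we see that $(y,y')$ and $(y,0)$ give the same $e$. For $(y,0)$ use the function $\psi(t)+|t'|+|t'|^2$, where $\psi$ is tame for $y$ with sufficiently small $\eps$. Choose the simplices with a full-dimensional face in $\RR^N\times0$. Then the field restricts to a $\delta$-field for $y$. So $y$ and $(y,y')$ give the same $e$, and likewise for $y'$. \qed

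\subsection{Proof of Theorem \ref{main}.}
Part (4) follows from Proposition \ref{exist}, the Arzel\`a--Ascoli theorem, and the proof of Proposition \ref{indep}. Part (2) follows from the Mayer--Vietoris sequence, since one field serves for all extremal subsets.

Let us prove (3). By Nash's theorem there is a free isometric embedding $y$ of $X$ into a sphere of radius $1/\sqrt2$. It is a chart. The Gaussian field $F'(t)=Z_0/\sqrt2+\langle Z,t\rangle$ has covariance $1-\frac12d^2+O(d^4)$ on $X$, and satisfies (\ref{gkf}). Let $\zeta_i$ be $F'(y(x_i))$ plus an independent noise of variance $\theta^2$. This defines a $\delta$-field $F$ with a genuine Gaussian law.

The proof of Proposition \ref{cauchy} applies to the pair $F,F'$. Indeed, (\ref{model}) holds for both, and adding $\ell$ to both is a bounded shift of the underlying standard Gaussian variables. Hence $e(\tau)$ equals the right side of (\ref{gkf}), which gives (3).

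It remains to prove (1). Let $\lambda<1$. The matrix $\lambda^2C_{ij}+1-\lambda^2$ defines a $\delta$-field on $\lambda X$. Its local laws are those of $\lambda\zeta+\sqrt{1-\lambda^2}\,Z_1$, with a single independent standard Gaussian $Z_1$. Therefore
$$e_{\lambda E}(\tau)=\EE\,e_E\big((\tau-\sqrt{1-\lambda^2}\,Z_1)/\lambda\big).$$
This operation fixes $\rho_0$, and $\EE H_j(\lambda u+\sqrt{1-\lambda^2}\,Z_1)=\lambda^jH_j(u)$. So $V_k(\lambda E)=\lambda^kV_k(E)$.

For $\lambda\ge1$ the map $\lambda y$ is a chart on $\lambda X$ with the same constant. By (\ref{tail}) and (T2), $\lambda^k|V_k(E)|\ls n(\lambda E)=O(\lambda^{\dim E})$. Hence $V_k(E)=0$ for $k>\dim E$.

Finally let $n=\dim X$, and let $X_1,\dots,X_m$ be disjoint compact convex subsets of $X$. They are Alexandrov spaces, and $y$ restricts to charts on them. For large $\lambda$ the sets $\lambda y(X_j)$ are far apart. So Lemma \ref{glue}(ii), applied to $|t|^2$ at height $1$, provides one function which is tame for $\lambda X$ and all $\lambda X_j$, with constants independent of $m$ and $\lambda$.

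Use one field for all these spaces, taking the points $x_i$ in $X_j$ whenever the cell meets its image. In Proposition \ref{cauchy} the terms $\Delta_a$ for $X$ and $X_j$ coincide over the interior of $X_j$. Thus (\ref{tail}) holds for the difference, with $S=X\setminus\bigcup\mathrm{int}\,X_j$ in place of $E$ on the right. Letting $\lambda\to\infty$, we obtain
$$\Big|V_n(X)-\sum_jV_n(X_j)\Big|\ls\limsup_{\lambda\to\infty}\lambda^{-n}n(\lambda S)\le C(X)\vol S .$$
Every regular point has small convex neighborhoods which, after rescaling, converge to a Euclidean ball \cite{nep}. By (3), (4) and homogeneity, the ratio of $V_n$ to the volume tends to $1$ for them. By Vitali's theorem, finitely many disjoint such neighborhoods make $\vol S$ arbitrarily small. Hence $V_n(X)=\vol X$. \qed

\end{document}
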